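\documentclass[a4paper,12pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=27mm]{geometry}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\W{{\mathcal W}}
\def\e{\varepsilon}
\def\ee{{\rm e}}
\def\la{\langle}
\def\ra{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}
\title[Optimal time scales for the Szeg\H{o} approximation]{Optimal time scales for the Szeg\H{o} approximation of the half-wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $i\partial_tu-|D|u=|u|^2u$ on the torus, for data of size $\e$ without negative modes. For every $s>\frac12$, we prove that the cubic Szeg\H{o} equation describes the solution in $H^s$ up to times of order $\e^{-2}(\log\frac1\e)^{2s+1}$, and in general no longer. Below the energy norm, the optimal time is $\e^{-3}$. The main step is to determine the largest growth of the $H^s$ norm under the Szeg\H{o} flow. Its logarithm is of order $t^{1/(2s+1)}$, so that exponential growth never occurs.
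\end{abstract}

\maketitle

\section{Introduction}

This paper deals with small solutions of the cubic half-wave equation on $\T=\R/2\pi\Z$,
\begin{equation}\label{HW}
i\partial_tu-|D|u=|u|^2u,\qquad u(0)=u_0,
\end{equation}
where $D=-i\partial_x$. We write $(f|g)=\int_\T f\bar g\,\frac{dx}{2\pi}$, $\la k\ra=1+|k|$, and
$$\|f\|_{H^s}^2=\sum_k\la k\ra^{2s}|\hat f(k)|^2,\qquad \|f\|_\W=\sum_k|\hat f(k)|.$$
Let $\Pi_+$ be the projector on the modes $k\ge0$, $\Pi_-=I-\Pi_+$, and $H^s_+=\Pi_+H^s$. Equation (\ref{HW}) is globally well posed in $H^s$ for $s\ge\frac12$, and it preserves the mass $\|u\|_{L^2}^2$, the momentum $(Du|u)$ and the energy $\frac12(|D|u|u)+\frac14\|u\|_{L^4}^4$, see \cite{GG2}. For $u_0\in H^s_+$, we want to compare $u$ with the solution $v$ of
\begin{equation}\label{SzT}
i\partial_tv-Dv=\Pi_+(|v|^2v),\qquad v(0)=u_0.
\end{equation}
In a moving frame, this is the cubic Szeg\H{o} equation of \cite{GG1},
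\begin{equation}\label{Sz}
i\partial_tw=\Pi_+(|w|^2w),\qquad w(0)=w_0.
\end{equation}

For $s>1$ and $\|u_0\|_{H^s}=\e$, G\'erard and Grellier \cite[Theorem 1.1]{GG2} proved that $\|u(t)-v(t)\|_{H^s}=O(\e^{3-\alpha})$ when $t\le c_\alpha\e^{-2}\log\frac1\e$, and that $\|u(t)\|_{L^\infty}=O(\e)$ when $t\le c\e^{-3}$. Pocovnicu \cite{Po} reduced the error by adding a quintic term to (\ref{SzT}). To our knowledge, neither time interval has been enlarged since. Our main result enlarges both, and identifies the exact length of the first one for every $s$ above the energy regularity.

\begin{theorem}\label{Main}
Let $s>\frac12$. There exist $c,C>0$ such that the following holds for $\e>0$ small enough.
\begin{enumerate}
\item[(i)] If $u_0\in H^s_+$ and $\|u_0\|_{H^s}\le\e$, then
$$\|u(t)-v(t)\|_{H^s}\le C\e^3\exp\Big(C(\e^2t)^{\frac1{2s+1}}\Big)\quad\text{for }\ 0\le t\le\frac c{\e^2}\Big(\log\frac1\e\Big)^{2s+1}.$$
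In particular, for every $\alpha>0$, the error is $O(\e^{3-\alpha})$ for $0\le t\le c_\alpha\e^{-2}(\log\frac1\e)^{2s+1}$.
\item[(ii)] There exist a rational $u_0\in H^s_+$ with $\|u_0\|_{H^s}=\e$, and a positive time $t\le C\e^{-2}(\log\frac1\e)^{2s+1}$, such that $\|u(t)-v(t)\|_{H^s}\ge\e$.
\item[(iii)] If $s>1$ and $u_0$ is as in {\rm(i)}, then $\|u(t)\|_{L^\infty}\le C\e$ for $0\le t\le c\e^{-4}$.
\end{enumerate}
\end{theorem}

Let us comment on this statement. First, it was pointed out in \cite{GG2} that an approximation up to a time $\e^{-2-\beta}$ would produce large solutions of (\ref{HW}). By (ii), no such approximation holds uniformly in $H^s$. It does hold in weaker norms, for all small data in the energy space $H^{1/2}_+$.

\begin{theorem}\label{Weak}
If $u_0\in H^{1/2}_+$ and $\|u_0\|_{H^{1/2}}\le\e$, with $\e$ small enough, then
\begin{equation}\label{L1}
\|u(t)-v(t)\|_{L^1}\le C\e^3(1+\e^2t)^2\qquad\text{for all }t\ge0.
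\end{equation}
Conversely, there exist a rational function $\phi\in H^{1/2}_+$ and $c,C>0$ such that, for $u_0=\e\phi$,
\begin{equation}\label{L1low}
\|u(t)-v(t)\|_{L^1}\ge c\,\e^3(\e^2t)^2\qquad\text{for }\ C\e^{-2}\le t\le c\,\e^{-3}.
\end{equation}
\end{theorem}

Interpolating (\ref{L1}) with the energy bound gives $\|u-v\|_{H^{s'}}\lesssim\e(\e+\e^3t)^{1-2s'}$ for $0\le s'<\frac12$. In these spaces, the relative error therefore tends to zero on $[0,T_\e]$, uniformly in the data, if and only if $T_\e=o(\e^{-3})$.

Next, the exponent $2s+1$ comes from a property of equation (\ref{Sz}) itself.

\begin{theorem}\label{Growth}
For $s>\frac12$, let $G_s(T)$ be the supremum of $\|w(t)\|_{H^s}$ over $0\le t\le T$ and over the solutions of {\rm(\ref{Sz})} with $\|w_0\|_{H^s}\le1$. There exist $c,C>0$ such that, for large $T$,
$$\exp\big(c\,T^{\frac1{2s+1}}\big)\le G_s(T)\le\exp\big(C\,T^{\frac1{2s+1}}\big).$$
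\end{theorem}

An exponential upper bound was known for $s>1$ \cite{GG1}, and generic smooth solutions grow faster than any power of $t$ along a sequence of times \cite{GG4}. In \cite[Remark 1]{GG4}, the optimality of the exponential rate is left open, with the expectation of a positive answer. This rate is indeed attained for some variants of (\ref{Sz}), see \cite{X,Th}. Theorem \ref{Growth} shows that the answer is negative for (\ref{Sz}).

Finally, the lower bounds in Theorem \ref{Main} (ii) and Theorem \ref{Growth} concern estimates which are uniform on a ball: the profile of the datum depends on $\e$ or on $T$. We do not know whether the time $\e^{-4}$ in (iii) is optimal.

Our estimates also provide the large solutions sought in \cite{GG2}.

\begin{corollary}\label{coro}
Let $s>\frac12$. There exist rational data $u_0^\e\in H^s_+$, with $\|u_0^\e\|_{H^s}=\e$ and tending to $0$ in $C^\infty(\T)$, and positive times $t_\e\le C\e^{-2}(\log\frac1\e)^{2s+1}$, such that the solutions of {\rm(\ref{HW})} satisfy
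$$\|u^\e(t_\e)\|_{H^s}\ge\e^{2-2s}\Big(\log\frac1\e\Big)^{-C}.$$
In particular, these norms tend to infinity if $s>1$.
\end{corollary}

The lower bound in \cite{GG2} was $\e(\log\frac1\e)^{2s-1}$. Corollary \ref{coro} is the analogue for (\ref{HW}) of the theorem of \cite{CKSTT} on the cubic Schr\"odinger equation on $\T^2$. Recently, Chen \cite{Ch} constructed solutions of (\ref{HW}) which grow exponentially in $H^s$ for $\frac12<s<\frac32$. They belong to a different regime, since they are built on a negative carrier frequency and their energy is bounded away from zero.

We do not use a Birkhoff normal form. In section \ref{Lax}, we compute the defect of the Szeg\H{o} Lax pair along the half-wave flow, and we show that the explicit formula of \cite{GG3} is stable under this defect. This gives (\ref{L1}) and Theorem \ref{Main} (iii). Section \ref{SecCor} describes a family of concentrating Szeg\H{o} solutions and derives the corollary. These solutions are constructed in section \ref{SecGrowth}, where Theorem \ref{Growth} is proved. Sections \ref{SecMain} and \ref{SecWeak} complete the proofs of Theorems \ref{Main} and \ref{Weak}.

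\section{An approximate Lax pair for the half-wave equation}\label{Lax}

\subsection{Rescaling and notation}
We write the solutions of (\ref{HW}) and (\ref{SzT}) as $\e u(\e^2t,x-t)$ and $\e w(\e^2t,x-t)$. From now on, $u$ is the rescaled unknown, and a dot denotes the derivative in $\tau=\e^2t$. Then $w$ solves (\ref{Sz}), $u(0)=w_0$, and $u_\pm=\Pi_\pm u$ satisfy
\begin{equation}\label{sys}
i\dot u_+=\Pi_+(|u|^2u),\qquad i\dot u_-=2\e^{-2}|D|u_-+\Pi_-(|u|^2u).
\end{equation}
Constants may depend on $s\ge\frac12$ and on a bound for $\|w_0\|_{H^s}$. It is enough to prove the upper bounds when $w_0$ is a trigonometric polynomial. Indeed, by the Cauchy theory of \cite{GG1,GG2}, the solutions with truncated data converge in $L^2$, locally uniformly in time. So all solutions below are smooth.

By conservation of mass and energy, $\|u\|_{H^{1/2}}\lesssim1$. Hence $u$ and $\dot u_+$ are bounded in every $L^p$, $p<\infty$. We shall use the fact that multiplication by an $H^{1/2}$ function maps $H^a$ into $H^{a'}$ if $-\frac12<a'<a\le\frac12$.

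We identify $L^2_+$ with the Hardy space of the unit disc, and $S$ denotes multiplication by $z=\ee^{ix}$. On $L^2_+$ we consider
$$T_fh=\Pi_+(fh),\qquad H_fh=\Pi_+(f\bar h),\qquad K_f=S^*H_f=H_fS.$$
The Hankel operator $H_f$ is antilinear, depends only on $\Pi_+f$, and satisfies $(H_fg|h)=(f|gh)$. Let $\|\cdot\|_1$ and $\|\cdot\|_2$ be the trace and Hilbert--Schmidt norms. For $f\in H^{1/2}_+$,
$$\|H_f\|_2=\|f\|_{H^{1/2}},\qquad K_f^2=S^*H_f^2S=H_f^2-(\cdot|f)f.$$
If $\rho_1\ge\rho_2\ge\dots$ are the singular values of $H_f$, then
\begin{equation}\label{sing}
\|f\|_\W\le2\|H_f\|_1,\qquad \rho_j\lesssim j^{-s}\|f\|_{H^s}.
\end{equation}
The first bound is read on two adjacent diagonals of the matrix $(\hat f(j+k))_{j,k\ge0}$. For the second one, deleting the first $J$ rows gives $J\rho_{2J}^2\le\sum_{j>J}\rho_j^2\le J^{1-2s}\|f\|_{H^s}^2$.

\subsection{The negative modes}

\begin{lemma}\label{neg}
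There exists $c>0$ such that, for $0\le\tau\le c\e^{-2}$,
\begin{equation}\label{neg1}
\|u_-\|_{H^1}\lesssim\e^2,\qquad\big|\,\|\dot u_-(\tau)\|_{L^2}^2-\|\dot u_-(0)\|_{L^2}^2\big|\lesssim\e^2(1+\tau).
\end{equation}
If $s>\frac12$, then moreover $\|\dot u_-\|_{H^{1/2}}\lesssim1$ and $\|u_-\|_{H^{4/3}}\lesssim\e^2$.
\end{lemma}

\begin{proof}
Set $m=\dot u_-$ and $G=2|u|^2\dot u_++u^2\overline{\dot u_+}$. Then $m(0)=-i\Pi_-(|w_0|^2w_0)$, and
\begin{gather}
u_-=\tfrac{\e^2}2|D|^{-1}\big(im-\Pi_-(|u|^2u)\big),\label{slave}\\
i\dot m=2\e^{-2}|D|m+\Pi_-(2|u|^2m+u^2\bar m+G).\label{eqm}
\end{gather}
Assume that $\|m\|_{L^2}\le\|m(0)\|_{L^2}+1$ on $[0,\tau]$. Then $\|u_-\|_{H^1}\lesssim\e^2$ by (\ref{slave}). Also, $\dot u$ is bounded in $L^2$, so $\ddot u_+$ is bounded in $L^{3/2}$, and $G,\dot G$ are bounded in $L^1$. Since $(u_+^2|m^2)=0$, equation (\ref{eqm}) gives
$$\frac d{d\tau}\Big(\tfrac12\|m\|_{L^2}^2-\Im(G|u_-)\Big)=\Im\big(u_-(2u_++u_-)\,\big|\,m^2\big)-\Im(\dot G|u_-).$$
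The right hand side is $O(\e^2)$, because $|(f|m^2)|\le\|f\|_{H^{1/2}}\|m\|_{L^2}^2$ and $H^1\cdot H^{1/2}\subset H^{1/2}$. As $(G|u_-)=O(\e^2)$, a continuity argument proves (\ref{neg1}).

If $s>\frac12$, then $m(0)$ is bounded in $H^{1/2}$. Consider
$$\mathcal E=2\e^{-2}(|D|m|m)+2(|u|^2m|m)+\Re(u^2|m^2)+2\Re(G|m).$$
By (\ref{eqm}), the terms of $\dot{\mathcal E}$ which contain $\dot m$ add up to $2\Re(i\dot m|\dot m)=0$. As long as $(|D|m|m)$ exceeds its initial value by at most $1$, the functions $m,\dot u,\dot G$ are bounded in every $L^p$, $p<\infty$. Hence $\dot{\mathcal E}=O(1)$, and $(|D|m|m)$ varies by $O(\e^2(1+\tau))$. By continuity, $\|m\|_{H^{1/2}}\lesssim1$ for $\tau\le c\e^{-2}$. We conclude by (\ref{slave}), since $|u|^2u$ is bounded in $H^{1/3}$.
\end{proof}

\subsection{The defect in the Lax equation}
For $u_-=0$, the next identity is the Lax pair identity of \cite{GG1}, and we follow the computation in \cite[Chapter 2]{GG4}.

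\begin{lemma}\label{defect}
We have $H_{|u|^2u}=T_{|u|^2}H_u+H_uT_{|u|^2}-H_u^3+E$, where
$$\|E\|_2\lesssim\|u\|_{H^{1/2}}^2\|u_-\|_{H^1},\qquad\|E\|_1\lesssim\|u\|_{H^{1/2}}^2\|u_-\|_{H^{4/3}}.$$
\end{lemma}

\begin{proof}
For $h\in L^2_+$, put $g=u\,\overline{\Pi_-(u\bar h)}$. Then $H_{|u|^2u}h=T_{|u|^2}H_uh+\Pi_+(u\bar g)$, and
$$\Pi_+g=T_{|u|^2}h-H_u^2h,\qquad\Pi_-g=\Pi_-\big(u_-\overline{\Pi_-(u\bar h)}\big).$$
This proves the identity, with $Eh=\Pi_+(u\,\overline{\Pi_-g})$. Multiplication by $u$ maps $L^2$ to $H^{-1/8}$ and $H^{1/8}$ to $L^2$. It remains to estimate $f\mapsto\Pi_-(u_-\bar f)$ from $\Pi_-H^{-1/8}$ to $H^{1/8}$, that is, the matrix $((jk)^{1/8}\hat u(-j-k))_{j,k\ge1}$. Its $j$-th row has $\ell^2$ norm at most $j^{1/4-a}\|u_-\|_{H^a}$. These bounds are square summable for $a=1$, and summable for $a=\frac43$.
\end{proof}

Let $U$ be the unitary solution of $i\dot U=T_{|u|^2}U$, $U(0)=I$. We set
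$$\tilde H=U^*H_uU,\qquad q=U^*u_+,\qquad\omega=U^*1,\qquad\Sigma=U^*S^*U,$$
$$A=\tilde H^2,\qquad B=U^*K_u^2U=A-(\cdot|q)q.$$
The $k$-th Fourier coefficient of $Uf$ is $(\Sigma^kf|\omega)$, so that
\begin{equation}\label{repr}
(Uf)(z)=\big((I-z\Sigma)^{-1}f\,\big|\,\omega\big),\qquad|z|<1.
\end{equation}
With $g=\Pi_+(|u|^2-|u_+|^2)$, we claim that
\begin{equation}\label{closed}
\begin{aligned}
\dot{\tilde H}&=iA\tilde H-iU^*EU,&\qquad\dot q&=-iU^*\Pi_+(|u|^2u_-),\\
\dot\omega&=iA\omega+iU^*g,&\dot\Sigma&=iB\Sigma-i\Sigma A-i(\cdot|\omega)U^*S^*g.
\end{aligned}
\end{equation}
The first line follows from the equation for $u_+$ and from Lemma \ref{defect}. The equation for $\omega$ follows from $T_{|u|^2}1=H_u^21+g$. For the last one, apply $S^*XSS^*=S^*X-(\cdot|1)S^*X1$ to $X=T_{|u|^2}-H_u^2$. Since $S^*XS=T_{|u|^2}-K_u^2$, this yields
$$[T_{|u|^2},S^*]=K_u^2S^*-S^*H_u^2-(\cdot|1)S^*g,$$
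and $\dot\Sigma=iU^*[T_{|u|^2},S^*]U$.

The same computation applies to $w$, with $u_-$, $E$ and $g$ replaced by $0$. We mark the corresponding objects with the index $0$. By antilinearity, $A_0=H_{w_0}^2$ is constant. So are $q_0=w_0$ and $B_0=K_{w_0}^2$, and
\begin{equation}\label{exact}
\omega_0=\ee^{i\tau A_0}1,\qquad\Sigma_0=\ee^{i\tau B_0}S^*\ee^{-i\tau A_0},\qquad U_0^*K_wU_0=\ee^{i\tau B_0}K_{w_0}.
\end{equation}
In particular, the singular values of $H_w$ are conserved. Formulas (\ref{repr}) and (\ref{exact}) give back the explicit formula of \cite{GG3}.

\subsection{The $L^\infty$ estimate}
Let $s>1$, and let $Z$ be the unitary solution of $\dot Z=\frac i2AZ$, $Z(0)=I$. By (\ref{closed}), the derivative of $Z^*\tilde HZ$ is $-iZ^*U^*EUZ$. Lemmas \ref{neg} and \ref{defect}, together with (\ref{sing}), give
$$\|u_+\|_\W\le2\|H_u\|_1\le2\|H_{w_0}\|_1+C\e^2\tau\lesssim1\qquad\text{for }\tau\le c\e^{-2}.$$
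Since $\|u_-\|_\W\lesssim\e^2$, Theorem \ref{Main} (iii) follows.

\subsection{The $L^1$ estimate}
In the rescaled variables, (\ref{L1}) reads
\begin{equation}\label{L1r}
\|u(\tau)-w(\tau)\|_{L^1}\lesssim\e^2(1+\tau)^2.
\end{equation}
By conservation of mass, we may assume $\tau\le1/\e$. The terms in (\ref{closed}) which contain $E$, $u_-$ or $g$ are $O(\e^2)$, in $L^2$ or in Hilbert--Schmidt norm. By antilinearity, the term $iA\tilde H$ does not contribute to $\dot A$. Hence
\begin{equation}\label{drift}
\|A-A_0\|_2+\|q-w_0\|_{L^2}+\|B-B_0\|_2\lesssim\e^2\tau.
\end{equation}
Duhamel's formula, in which only unitary groups appear, then gives
$$\|\omega-\omega_0\|_{L^2}+\|\Sigma-\Sigma_0\|_2\lesssim\e^2(1+\tau)^2.$$
Expanding in powers of $z$, we see that $((I-z\Sigma_0)^{-1}w_0|f)=(H_wU_0f)(z)$ for $f\in L^2_+$. Let $(f_j)$ be an orthonormal basis of $L^2_+$. Using (\ref{repr}) for $u_+=Uq$ and $w=U_0w_0$, and the resolvent identity, we obtain in the unit disc
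$$u_+-w=U(q-w_0)+H_wU_0(\omega-\omega_0)+z\sum_j(H_wU_0f_j)\cdot\big(U(\Sigma-\Sigma_0)f_j\big).$$
By the Cauchy--Schwarz inequality, the last sum has $L^1$ norm at most $\|H_w\|_2\|\Sigma-\Sigma_0\|_2$. Together with (\ref{neg1}), this proves (\ref{L1r}).

\section{Proof of Corollary \ref{coro}}\label{SecCor}

All our lower bounds in $H^s$ rely on the following solutions, which are constructed in section \ref{SecColl}.

\begin{proposition}\label{coll}
Let $s>\frac12$. For every large integer $N$, there exist a rational solution $w$ of {\rm(\ref{Sz})}, with $H_w$ of rank $N$, and a time $0<\tau_*\lesssim N^{2s+1}$, with the following properties. At time $0$,
$$\|w_0\|_{H^s}=1,\qquad\|w_0\|_{H^a}\le C_aN^a\ \ (a\ge0),\qquad\|\Pi_-(|w_0|^2w_0)\|_{L^2}\gtrsim N^{-3s}.$$
The Fourier coefficients of $w_*=w(\tau_*)$ are nonnegative, and
\begin{equation}\label{tail}
\hat w_*(0)\gtrsim N^{-s},\qquad\sum_{k>\ee^{N/40}}\la k\ra\,\hat w_*(k)^2\gtrsim N^{1-2s}.
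\end{equation}
\end{proposition}

Choose $N=\lceil80\log\frac1\e\rceil$ and $u_0^\e=\e w_0$, which tends to $0$ in $C^\infty$. Put $L=\e^{-2}N^{-6s-2}$, so that $L\le\ee^{N/40}$. By (\ref{L1r}) and the $H^{1/2}$ bounds,
$$\Big|\sum_{0\le k\le L}\la k\ra\big(|\hat u(\tau_*,k)|^2-\hat w_*(k)^2\big)\Big|\lesssim L\,\|u(\tau_*)-w_*\|_{L^1}\lesssim L\e^2N^{4s+2}=N^{-2s}.$$
Both flows preserve $\sum_{k\in\Z}(1+k)|\hat f(k)|^2$, hence $\|u_+\|_{H^{1/2}}\ge\|w\|_{H^{1/2}}$. In view of (\ref{tail}), we infer
$$\sum_{k>L}\la k\ra|\hat u(\tau_*,k)|^2\gtrsim N^{1-2s}.$$
Therefore $\|u(\tau_*)\|_{H^s}\gtrsim(L/N)^{s-1/2}$. Multiplying by $\e$, we get the corollary, with $t_\e=\e^{-2}\tau_*$.

\section{Proof of Theorem \ref{Growth}}\label{SecGrowth}

In the first three subsections, $w_0$ is a polynomial with $\|w_0\|_{H^s}\le1$. At every time, $H_w$ then has finite rank, and its singular values satisfy $\rho_j\le\min(1,Cj^{-s})$. Given $\tau\ge0$, the letter $M$ stands for a quantity $C\exp(C\tau^{1/(2s+1)})$, where $C$ depends only on $s$ and may change from line to line. For $|z|<1$, we denote by $k_z$ the reproducing kernel of $L^2_+$, whose $L^2$ norm is $\|k_z\|=(1-|z|^2)^{-1/2}$.

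\subsection{A pointwise estimate}
The next bound uses nothing about $w$ except its singular values.

\begin{lemma}\label{point}
Let $w=w(\tau)$. For $|t|\le\tau$ and $|z|<1$,
$$\big|(\ee^{itH_w^2}w)(z)\big|\le M\|k_z\|^{1/2}.$$
\end{lemma}

\begin{proof}
We begin with a resolvent version of the remark of Adamyan, Arov and Krein \cite{AAK} that the two members of a Schmidt pair have the same modulus. For $y>0$, let
$$a=(I+yH_w^2)^{-1}1,\qquad b=H_wa=(I+yH_w^2)^{-1}w.$$
Since $a=1-yH_wb$, we have, for $k\ge1$,
$$(S^ka|a)=-y\,(S^k(ab)|w)=-y\,(S^kb|b).$$
Thus the real function $|a|^2+y|b|^2$ is constant on $\T$. Its mean is $(1|a)\le1$, so $\sqrt y\,|b|\le1$ on $\T$, hence in the disc. In other words, the rational function
$$F(\mu)=\mu\,\big((\mu^2-H_w^2)^{-1}w\,\big|\,k_z\big)$$
satisfies $|F|\le1$ on the imaginary axis. It vanishes at infinity. Since $w=H_w1$ is orthogonal to $\ker H_w$, its poles lie among the nonzero $\pm\rho_j$, and they are simple.

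Let $0<\delta\le1$. At most $C\delta^{-1/(2s)}\le C/\delta$ singular values exceed $\sqrt\delta/6$. We can therefore choose $r\in[\sqrt\delta/4,\sqrt\delta/3]$ such that $r^2$ is at distance at least $c\delta^2$ from the spectrum of $H_w^2$. Then $|F|\le C\delta^{-2}\|k_z\|$ for $|\mu|=r$. We apply the two constants theorem to
$$F(\mu)\prod_{\rho_j>r}\frac{\mu-\rho_j}{\mu+\rho_j}\qquad\text{in the domain }\{\Re\mu>0,\ |\mu|>r\}.$$
The harmonic measure of the half circle is $\frac2\pi$ times the angle under which $[-ir,ir]$ is seen from $\mu$. For $|\mu|\ge3r$, it is at most $\frac4\pi\arcsin\frac13<\frac12$. Consequently,
\begin{equation}\label{two}
|F(\mu)|\le C\delta^{-1}\|k_z\|^{1/2}\prod_{\rho_j>r}\Big|\frac{\mu+\rho_j}{\mu-\rho_j}\Big|,\qquad\Re\mu\ge0,\ |\mu|\ge\sqrt\delta.
\end{equation}

Let $\gamma$ be the curve formed by the points at distance $\delta$ from $[0,1]$, and let $\mu^2\in\gamma$. In (\ref{two}), the factors with $\rho_j\notin[|\mu|/2,2|\mu|]$ are at most $3$, and there are $O(\delta^{-1/(2s)})$ of them. Each other factor equals $|\mu+\rho_j|^2/|\mu^2-\rho_j^2|\le9|\mu|^2/\delta$, and there are $O(|\mu|^{-1/s})$ of them. Since $|\mu|^2\ge\delta$, we have
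$$|\mu|^{-1/s}\log(9|\mu|^2/\delta)\lesssim\delta^{-1/(2s)}.$$
Cauchy's formula now yields
$$\big|(\ee^{itH_w^2}w)(z)\big|=\frac1{2\pi}\Big|\int_\gamma\ee^{it\zeta}\frac{F(\sqrt\zeta)}{\sqrt\zeta}\,d\zeta\Big|\lesssim\delta^{-3/2}\exp\big(\tau\delta+C\delta^{-1/(2s)}\big)\|k_z\|^{1/2}.$$
We conclude by taking $\delta=(1+\tau)^{-2s/(2s+1)}$.
\end{proof}

\subsection{A gain of regularity}

\begin{lemma}\label{gain}
There exists $\kappa=\kappa(s)\in(0,\frac12)$ such that $\sum_k\la k\ra^\kappa|\hat w(\tau,k)|\le M$.
\end{lemma}

\begin{proof}
Set $V=U_0\ee^{i\tau A_0}$ and $\Omega=\ee^{-i\tau A_0}\ee^{i\tau B_0}$. By (\ref{repr}) and (\ref{exact}), we have $(Vf)(z)=((I-z\Omega S^*)^{-1}f|1)$. The resolvent identity gives
$$(Vf)(z)=f(z)+z\,\big(V(\Omega-I)f_z\big)(z),\qquad f_z=S^*(I-zS^*)^{-1}f.$$
Here $|\hat f_z(k)|\le\sum_{l>k}|\hat f(l)|$, so $\|f_z\|_{L^2}\le2\|f\|_{H^1}$ by the dual Hardy inequality. Since $A_0-B_0=(\cdot|w_0)w_0$,
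$$V(\Omega-I)f_z=-i\int_0^\tau(\ee^{itB_0}f_z|w_0)\,V\ee^{-itA_0}w_0\,dt.$$
Moreover $V\ee^{-itA_0}w_0=\ee^{i(\tau-t)H_w^2}w$, where $w=w(\tau)$. By Lemma \ref{point}, we get $|(Vf)(z)|\le M\|k_z\|^{1/2}\|f\|_{H^1}$, which means that
$$\|V^*k_z\|_{H^{-1}}\le M\|k_z\|^{1/2}.$$

Let $\beta=\min(1,s-\frac12)$. The Hilbert--Schmidt norm of $H_{w_0}:H^{-\beta}_+\to L^2_+$ is at most $\|w_0\|_{H^{\beta+1/2}}\le1$. As $H_w^2=VA_0V^*$ and $V$ is unitary, interpolation yields
$$\|H_wk_z\|_{L^2}=\|H_{w_0}V^*k_z\|_{L^2}\le\|V^*k_z\|_{H^{-\beta}}\le M\|k_z\|^{1-\beta/2}.$$
Now $(H_wk_z|k_z)=(w|k_z^2)$ is the derivative of $zw(z)$. This derivative is thus bounded by $M(1-|z|)^{\beta/4-1}$, and the Hardy--Littlewood theorem gives $\|w\|_{C^{\beta/4}}\le M$.

Let $\Delta_j$ be the Littlewood--Paley blocks, and fix $p$ with $\max(1,1/s)<p<2$. By Peller's theorem \cite[Chapter 6]{Pe}, $\sum_j2^j\|\Delta_jw\|_{L^p}^p\lesssim\sum_j\rho_j^p\lesssim1$. Hence
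$$\|\Delta_jw\|_\W^2\lesssim2^j\|\Delta_jw\|_{L^2}^2\le2^j\|\Delta_jw\|_{L^p}^p\|\Delta_jw\|_{L^\infty}^{2-p}\le M\,2^{-j(2-p)\beta/4}.$$
The lemma follows with $\kappa=(2-p)\beta/16$.
\end{proof}

\subsection{The upper bound}
The usual symmetrization gives
$$\frac d{d\tau}\|w\|_{H^s}^2\lesssim\sum_{\substack{k_1+k_3=k_2+k_4\\k_j\ge0}}\big|\la k_1\ra^{2s}-\la k_2\ra^{2s}+\la k_3\ra^{2s}-\la k_4\ra^{2s}\big|\prod_{j=1}^4|\hat w(k_j)|.$$
We may assume that $k_1$ is the largest index and that $k_2\ge k_4$. Then $0\le k_1-k_2=k_4-k_3\le k_4$ and $k_1\le2k_2$. The multiplier is therefore at most
$$C\la k_4\ra\la k_1\ra^{2s-1}\lesssim\la k_1\ra^s\la k_2\ra^{s-\kappa}\la k_4\ra^\kappa.$$
By Lemma \ref{gain} and conservation of mass,
$$\frac d{d\tau}\|w\|_{H^s}^2\le M\|w\|_{H^s}\|w\|_{H^{s-\kappa}}\le M\|w\|_{H^s}^{2-\kappa/s}.$$
Integrating, we obtain the upper bound in Theorem \ref{Growth}, in the form
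\begin{equation}\label{upper}
\|w(\tau)\|_{H^s}\le C\exp\big(C\tau^{\frac1{2s+1}}\big).
\end{equation}

\subsection{The lower bound}\label{SecColl}
By (\ref{tail}), $\|w(\tau_*)\|_{H^s}\ge\ee^{cN}$ with $\tau_*\le CN^{2s+1}$. So it only remains to prove Proposition \ref{coll}.

We use the inverse spectral theorem of G\'erard and Grellier \cite[Theorem 2 and Chapter 3]{GG4}, in the case where all the Blaschke products equal $1$ at time $0$. Given $\rho_1>\sigma_1>\dots>\rho_N>\sigma_N>0$, the matrix
$$\mathcal C(t,z)=\bigg(\frac{\rho_j\ee^{it\rho_j^2}-z\sigma_k\ee^{it\sigma_k^2}}{\rho_j^2-\sigma_k^2}\bigg)_{1\le j,k\le N}$$
is invertible for $|z|\le1$, and the sum $W(t,z)$ of the entries of its inverse solves (\ref{Sz}). With $W_0=W(0)$, the operators $H_{W_0}$ and $K_{W_0}$ have rank $N$, and their nonzero singular values are the $\rho_j$ and the $\sigma_k$ respectively. The projections $e_j$ and $e'_k$ of $W_0$ on the corresponding eigenlines of $H_{W_0}^2$ and $K_{W_0}^2$ are nonzero, and satisfy $H_{W_0}e_j=\rho_je_j$, $K_{W_0}e'_k=\sigma_ke'_k$.

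The Fourier coefficients of $W_0$ are real, hence so are those of $e_j$ and $e'_k$. It follows that the matrices
$$\Gamma=(\hat W_0(j+k))_{j,k\ge0},\qquad\Gamma'=(\hat W_0(j+k+1))_{j,k\ge0}$$
are positive semidefinite, with nonzero eigenvalues $\rho_j$ and $\sigma_k$ respectively.

In \cite{GG4}, growth is obtained by letting a fixed number of singular values collapse. Here their number tends to infinity, and we choose them so that $W$ behaves like $N$ solitons which collide at time $0$ and are well separated at a time of order $N$.

\medskip\noindent{\it Step 1. Choice of the singular values.}
Let $\eta>0$ be a small absolute constant. In Steps 1 and 2, implicit constants do not depend on $\eta$ or $N$. Put
$$h=\frac\eta N,\qquad T=\frac1{2h},\qquad\varphi(y)=\max\big(6(y-1)(2-y),0\big).$$
Define $y_j\in[1,2]$ by $\int_{y_j}^2\varphi=j/N$, so that $y_j-y_{j+1}\ge\frac2{3N}$. Let $\sigma_j$ be the smallest number $\ge y_j$ such that $T\sigma_j^2\in2\pi\Z$, and let $\rho_j=\sigma_j+h$. Then $0\le\rho_j-y_j\le8h$. For small $\eta$, these numbers lie in $[1,3]$, they interlace, and $\rho_j-\rho_{j+1}\ge\frac1{2N}$. Moreover,
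\begin{equation}\label{phases}
\ee^{iT\sigma_k^2}=1,\qquad\ee^{iT\rho_j^2}=\Psi(\rho_j),\quad\text{where }\Psi(\rho)=\ee^{i(\rho-h/2)}.
\end{equation}

For $\xi\in\C$ outside the disjoint discs $\mathcal D_j=\{|\xi-\rho_j|<\frac1{4N}\}$, we have
\begin{equation}\label{sums}
\sum_j\frac1{|\xi-\rho_j|^2}\lesssim N^2,\qquad\Big|\sum_j\frac1{\xi-\rho_j}\Big|\lesssim N.
\end{equation}
The first bound follows from the separation of the $\rho_j$. For the second one, observe that $\#\{j:\rho_j\le y\}=N\int_{-\infty}^y\varphi+O(1)$. If $|\Im\xi|\ge1/N$, an integration by parts shows that the sum is $N\int\frac{\varphi(y)}{\xi-y}dy+O(N)$. This Cauchy integral is bounded, since $\varphi$ is Lipschitz with compact support. If $|\Im\xi|<1/N$, we compare with the point $\Re\xi+i/N$ by means of the first bound.

Define $P$ and its residues $\nu_j>0$ by
$$P(\xi)=\prod_j\frac{\xi-\sigma_j}{\xi-\rho_j}=\prod_j\Big(1+\frac h{\xi-\rho_j}\Big)=1+\sum_j\frac{\nu_j}{\xi-\rho_j}.$$
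By (\ref{sums}), $P=1+O(\eta)$ outside the discs. The maximum principle in $\mathcal D_l$, applied to the product without its $l$-th factor, gives $\nu_l=h(1+O(\eta))$. Therefore $\sum_{j\ne l}\nu_j/(\xi-\rho_j)=O(\eta)$ outside the discs, and also in $\mathcal D_l$ by the maximum principle. We deduce that, for every $\xi\in\C$, if $\rho_l$ is a point of $\{\rho_j\}$ closest to $\xi$,
\begin{equation}\label{cancel}
\Big|\sum_{j\ne l}\frac{\nu_j\psi(\rho_j)}{\xi-\rho_j}\Big|\lesssim\eta\,\|\psi\|_{C^1},\qquad\psi\in C^1([1,3]).
\end{equation}
Indeed, $|\psi(\rho_j)-\psi(\rho_l)|\le2\|\psi\|_{C^1}|\xi-\rho_j|$, and $\sum_j\nu_j\lesssim\eta$.

\medskip\noindent{\it Step 2. The solution at time $T$.}
We claim that the rational function $W(T,\cdot)$ satisfies
\begin{equation}\label{disc}
|W(T,z)|\lesssim1\qquad\text{for }|z|\le1+h/20.
\end{equation}
By continuity and the maximum principle, we may assume that $|z|\ge1$ and that $\mathcal C(T,z)$ is invertible. Write $z=\Psi(\xi)$ with $|\Re\xi-2|\le\pi$, and choose $l$ as in (\ref{cancel}). Let $X$ solve $\mathcal C(T,z)X=(1,\dots,1)$, and set
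$$f(\mu)=\sum_k\frac{X_k}{\mu-\sigma_k},\qquad g(\mu)=-f(-\mu),\qquad Y_j=\nu_jf(\rho_j).$$
By (\ref{phases}), the entries of $2\,\mathcal C(T,z)$ are $\frac{\Psi(\rho_j)-z}{\rho_j-\sigma_k}+\frac{\Psi(\rho_j)+z}{\rho_j+\sigma_k}$. The linear system thus reads
\begin{equation}\label{lin}
(\Psi(\rho_j)-z)\frac{Y_j}{\nu_j}+(\Psi(\rho_j)+z)\,g(\rho_j)=2,\qquad1\le j\le N.
\end{equation}
The partial fraction expansion of $fP$ is $\sum_jY_j/(\mu-\rho_j)$. Hence
$$W(T,z)=\sum_kX_k=\sum_jY_j,\qquad g(\mu)=\sum_jY_j\,\chi(\mu,\rho_j),$$
where
$$\chi(\mu,\rho)=\frac1{\mu+\rho}\prod_k\Big(1+\frac h{\mu+\sigma_k}\Big).$$
On $[1,3]^2$, the function $\chi$ is bounded in $C^2$, and $\frac16\le\chi\le1$.

The function $\rho\mapsto(\xi-\rho)/(\Psi(\rho)-z)$ is bounded in $C^1([1,3])$, because $|\Re\xi-\rho|\le\pi+1<2\pi$. So (\ref{lin}) shows that $Y_j=\nu_j\psi(\rho_j)/(\xi-\rho_j)$ for $j\ne l$, with $\|\psi\|_{C^1}\lesssim1+\|g\|_{C^1}$. Applying (\ref{cancel}) to $\psi$, $\psi\chi(\mu,\cdot)$ and $\psi\,\partial_\mu\chi(\mu,\cdot)$, we find
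$$|W(T,z)-Y_l|+\|g-Y_l\,\chi(\cdot,\rho_l)\|_{C^1}\lesssim\eta\,(1+\|g\|_{C^1}).$$
For small $\eta$, this implies $\|g\|_{C^1}\lesssim1+|Y_l|$, so the right hand side is $O(\eta(1+|Y_l|))$. With $\chi_l=\chi(\rho_l,\rho_l)$, the $l$-th equation in (\ref{lin}) becomes
$$\big[(\nu_l^{-1}+\chi_l)\Psi(\rho_l)-(\nu_l^{-1}-\chi_l)z\big]\,Y_l=2+O\big(\eta(1+|Y_l|)\big).$$
The bracket has modulus at least $2\chi_l-(|z|-1)/\nu_l\ge\frac13-\frac1{10}$. Thus $|Y_l|\lesssim1$ if $\eta$ is small, and (\ref{disc}) is proved.

We now fix $\eta$. Since $W(-T,z)=\overline{W(T,\bar z)}$, Parseval's formula on the circle of radius $1+h/20$ gives
\begin{equation}\label{nice}
\|W(-T)\|_{H^a}\le C_aN^a,\qquad a\ge0.
\end{equation}

\medskip\noindent{\it Step 3. The solution at time $0$.}
The Fourier coefficients of $W_0$ are the diagonal entries of $\Gamma$ and $\Gamma'$, so they are nonnegative. We have $\|W_0\|_{L^2}^2=\sum(\rho_j^2-\sigma_j^2)\ge2\eta$ and $\|W_0\|_{H^{1/2}}^2=\sum\rho_j^2\le9N$. Also $\Gamma\le\Gamma^2\le3\Gamma$, whence $\hat W_0(0)\ge\frac13\|W_0\|_{L^2}^2\gtrsim1$. With $L=\lfloor\ee^{N/40}\rfloor$ and $N$ large, the Cauchy--Schwarz inequality gives
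$$\sum_{j\le L}\Gamma_{jj}=\sum_{j\le L}\hat W_0(2j)\le3\sqrt N\,\big(1+\log(1+L)\big)^{1/2}\le\frac N2.$$
As ${\rm Tr}\,\Gamma\ge N$, we obtain
$$\sum_{k>L}\la k\ra\hat W_0(k)^2\ge\sum_{j>L}(\Gamma^2)_{jj}\ge\sum_{j>L}\Gamma_{jj}\ge\frac N2.$$

The Fourier coefficient of index $-1$ of $|W|^2W$ is the conjugate of $(K_WW|W)$. By (\ref{exact}) and (\ref{phases}), it has the same value at times $-T$ and $0$. The operators $K_{W_0}=H_{W_0}S$ and $H_{W_0}$ have the same rank, hence the same range, and this range contains $W_0$. Since $\sigma_k\ge1$, we get $(K_{W_0}W_0|W_0)\ge\|W_0\|_{L^2}^2\gtrsim1$.

Finally, let $\lambda=1/\|W(-T)\|_{H^s}$. By (\ref{nice}) and conservation of mass, $N^{-s}\lesssim\lambda\lesssim1$. The solution $w(\tau)=\lambda W(\lambda^2\tau-T)$ and the time $\tau_*=T/\lambda^2$ have all the properties stated in Proposition \ref{coll}.

\section{Proof of Theorem \ref{Main}}\label{SecMain}

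Part (iii) was proved in section \ref{Lax}. We set $r=u_+-w$, which satisfies
\begin{equation}\label{eqr}
i\dot r=\Pi_+\big(|u_+|^2u_+-|w|^2w\big)+\Pi_+\big(2|u_+|^2u_-+u_+^2\overline{u_-}+\mathcal R\big).
\end{equation}
Here $\mathcal R$ collects the terms of $|u|^2u$ which are at least quadratic in $u_-$. We shall use the tame estimate $\|fg\|_{H^s}\lesssim\|f\|_{H^s}\|g\|_\W+\|f\|_\W\|g\|_{H^s}$.

\subsection{The approximation}
Fix $0<\kappa<\min(1,s-\frac12)$, so that $H^{s-\kappa}\subset\W$. From
$$|\la k\ra^s-\la l\ra^s|\lesssim\la k-l\ra^s+\la k-l\ra^\kappa\la l\ra^{s-\kappa},$$
we get the first of the two following inequalities. The second one holds for $f\in L^2_+$, and is immediate on Fourier coefficients:
\begin{equation}\label{comm}
\|[\la D\ra^s,b]f\|_{L^2}\lesssim\|b\|_{H^s}\|f\|_{H^{s-\kappa}},\qquad\|\Pi_+(b\bar f)\|_{H^s}\le\|b\|_{H^s}\|f\|_\W.
\end{equation}

Let $\|w_0\|_{H^s}\le1$, $T\le c(\log\frac1\e)^{2s+1}$, and $X=2+T+\sup_{[0,T]}\|w\|_{H^s}$. We work on an interval $[0,T']\subset[0,T]$ where $\|u-w\|_{H^s}\le1$. Consider
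$$y=u_-+\tfrac{\e^2}2|D|^{-1}\Pi_-(|u_+|^2u_+).$$
Observe that $\Pi_-(u_+^2\overline{u_-})=0$, and that $\|\mathcal R\|_{H^s}\lesssim\e^2X^2$ by (\ref{neg1}) and the tame estimate. Hence
$$i\dot y=2\e^{-2}|D|y+2\Pi_-(|u_+|^2y)+O(\e^2X^5)\qquad\text{in }H^s.$$
Since $|u_+|^2$ is real, (\ref{comm}) gives
\begin{equation}\label{ineq}
\frac d{d\tau}\|y\|_{H^s}\lesssim X^2\|y\|_{H^{s-\kappa}}+\e^2X^5.
\end{equation}
Moreover, $\|y(0)\|_{H^s}$ and $\|y\|_{L^1}$ are $O(\e^2)$. We integrate (\ref{ineq}) and use
$$\|f\|_{H^{s-\kappa}}\le L^{-\kappa}\|f\|_{H^s}+CL^{s+1/2}\|f\|_{L^1},$$
where $L^\kappa$ is a large multiple of $X^3$. The first term is absorbed, and $\sup\|y\|_{H^s}\le\e^2X^C$. The same bound follows for $u_-$.

Next, we have
$$|u_+|^2u_+-|w|^2w=(|u_+|^2+|w|^2)\,r+u_+w\,\bar r.$$
By (\ref{eqr}) and (\ref{comm}), $r$ satisfies (\ref{ineq}) with $X^C$ in place of $X^5$. We know that $r(0)=0$, and that $\|r\|_{L^1}\lesssim\e^2X^2$ by (\ref{L1r}). The same absorption argument and (\ref{upper}) lead to
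$$\sup_{[0,T']}\|u-w\|_{H^s}\le\e^2X^C\le C\e^2\exp\big(CT^{\frac1{2s+1}}\big).$$
If $c$ and $\e$ are small, the right hand side is less than $\frac12$. By continuity we can take $T'=T$, which proves (i).

\subsection{Failure of the approximation}
We show that the fast oscillations of $u_-$ have a large effect once $w$ is concentrated. Let $w$ be given by Proposition \ref{coll}, with $N=\lceil C_0\log\frac1\e\rceil$. By (\ref{tail}), we can fix $C_0$ so that
$$R:=\|w_*\|_{H^s}\ge\e^{-5}.$$
We write $a\lessapprox b$ if $a\le N^Cb$ for some $C=C(s)$. Let $J=[\tau_*,\tau_*+\pi\e^2]$. To prove (ii), it is enough to derive a contradiction from the assumption
\begin{equation}\label{absurd}
\|u-w\|_{H^s}\le1\quad\text{on }J.
\end{equation}

Put $m_*=\dot u_-(\tau_*)$. Lemma \ref{neg} and Proposition \ref{coll} give $\|m_*\|_{L^2}\gtrsim N^{-3s}$ and $\|m_*\|_{H^{1/2}}\lesssim1$. Hence there is an integer $k$ such that $1\le k\lessapprox1$ and $|\hat m_*(-k)|\gtrapprox1$. By Lemma \ref{neg} again, $\partial_\tau(|u|^2u)$ is bounded in $L^2$. Thus (\ref{slave}) and (\ref{eqm}) show that, on $J$,
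$$u_-=f_*+\tfrac{i\e^2}2|D|^{-1}\ee^{-2i\e^{-2}(\tau-\tau_*)|D|}m_*+O(\e^4)\qquad\text{in }H^1,$$
where $f_*$ does not depend on $\tau$. We introduce
$$[f]=\frac1{|J|}\int_J\ee^{-2ik\e^{-2}(\tau-\tau_*)}f(\tau)\,d\tau,\qquad\|f\|_*=\|f\|_\W+R^{-1}\|f\|_{H^s}.$$
A norm of this type is also used in \cite{Ch}. It satisfies $\|fg\|_*\lesssim\|f\|_*\|g\|_*$. From the expansion of $u_-$ and from (\ref{absurd}), we get
\begin{equation}\label{osc}
\|[u_-]\|_*+\big\|[\overline{u_-}]-\gamma\ee^{ikx}\big\|_*\lessapprox\e^4,\qquad|\gamma|=\frac{\e^2}{2k}|\hat m_*(-k)|\gtrapprox\e^2.
\end{equation}

As $H_w$ has rank $N$, (\ref{sing}) gives $\|w\|_\W\le2\sqrt N$. Gronwall's lemma then gives $\|w\|_{H^s}\le2R$ on $J$. Interpolating between (\ref{L1r}) and (\ref{absurd}), we find $\|r\|_\W\lessapprox\e^\theta$ for some $\theta\in(0,1)$. Using the equations, we infer that, on $J$,
$$\|w\|_*+\|\dot w\|_*\lessapprox1,\qquad\|u_-\|_*\lesssim\e^2,\qquad\|r\|_*+\|\dot r\|_*+\|u_+-w_*\|_*\lessapprox\e^\theta.$$
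In particular, $|u_+|^2u_+-|w|^2w$ varies by $\lessapprox\e^{2+\theta}$ on $J$ in the norm $\|\cdot\|_*$. We apply $[\,\cdot\,]$, which vanishes on constants, to (\ref{eqr}). By (\ref{osc}),
$$\big\|[i\dot r]-\gamma\ee^{ikx}w_*^2\big\|_*\lessapprox\e^{2+\theta}.$$
The coefficients of $w_*$ are nonnegative, so $\|\ee^{ikx}w_*^2\|_{H^s}\ge\hat w_*(0)R\gtrapprox R$. It follows that
$$\|[\dot r]\|_{H^s}\gtrapprox\e^2R\ge\e^{-3}.$$
On the other hand, an integration by parts and (\ref{absurd}) give $\|[\dot r]\|_{H^s}\lesssim k\e^{-2}\lessapprox\e^{-2}$. This is a contradiction for small $\e$, and Theorem \ref{Main} is proved.

\section{End of the proof of Theorem \ref{Weak}}\label{SecWeak}

It remains to prove (\ref{L1low}). We exhibit a solution along which the drift allowed by (\ref{drift}) actually takes place.

\subsection{A resonant solution}
Let $a,b\in(0,1)$, to be fixed below. For $|\beta|=b$, set
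$$\Theta=z\,\frac{z+a}{1+az},\qquad\phi_\beta=\frac1{1-\beta\Theta},\qquad Q=\frac1{1-b^2},\qquad\sigma=bQ.$$
Since $|\Theta|=1$ on $\T$, we have $|\phi_\beta|^2=Q(\phi_\beta+\overline{\phi_\beta}-1)$. As $\Theta(0)=0$, this implies
\begin{gather*}
\Pi_+(|\phi_\beta|^2\phi_\beta)=Q^2\phi_\beta+Q\beta\Theta\phi_\beta^2,\qquad\Pi_-(|\phi_\beta|^2\phi_\beta)=Q^2(\overline{\phi_\beta}-1),\\
K_{\phi_\beta}\phi_\beta=Q\bar z(\phi_\beta-1),\qquad K_{\phi_\beta}^2\phi_\beta=(Q^2-Q)\phi_\beta=\sigma^2\phi_\beta.
\end{gather*}
We take $w_0=\phi=\phi_b$. Then $w(\tau)=\ee^{-iQ^2\tau}\phi_\beta$, with $\beta=b\,\ee^{-iQ\tau}$.

For $j=0,1,2$, let $y_j(f)=((K_f^2-\sigma^2)^jK_ff|f)$. By (\ref{exact}), along every smooth solution of (\ref{Sz}),
\begin{equation}\label{chain}
\dot y_j=i\sigma^2y_j+iy_{j+1},\qquad j=0,1.
\end{equation}
We differentiate $y_1(f)=(K_ff|(K_f^2-\sigma^2)f)$ at $w$. Both $w$ and $K_ww$ lie in the kernel of $K_w^2-\sigma^2$, so that
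$$dy_1(w)F=(K_ww\,|\,K_FK_ww+K_wK_Fw)=\big(z(K_ww)^2\big|F\big)+\sigma^2(F|zw^2).$$
Define
$$\ell_\tau(f)=\ee^{-i\sigma^2\tau}\,dy_1(w)\big(-i\Pi_+(2|w|^2f+w^2\bar f)\big),\qquad\nu=|D|^{-1}\Pi_-(|w|^2w).$$
The $\R$-linear forms $\ell_\tau$ and $\dot\ell_\tau$ are uniformly bounded on $L^2$.

\begin{lemma}\label{mean}
The function $\tau\mapsto\ell_\tau(\nu)$ is periodic. For suitable $a$ and $b$, its mean value $\Lambda$ is not zero.
\end{lemma}

\begin{proof}
Let $G_\beta$ be the value of $2|w|^2\nu+w^2\bar\nu$ when $w$ is replaced by $\phi_\beta$. The formulas above give
$$\ell_\tau(\nu)=iQ^2\ee^{iQ\tau}\Big[\big(\bar z(\phi_\beta-1)^2\big|G_\beta\big)-b^2\big(G_\beta\big|z\phi_\beta^2\big)\Big],$$
which is periodic. Let $\Xi=|D|^{-1}\Theta$. As $b\to0$, we have $G_\beta=2\,\overline{\beta\Xi}+\beta\Xi+O(b^2)$. Among the cubic terms in the bracket, only the multiples of $b^2\beta$ contribute to the mean. Thus
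$$\Lambda=ib^3\big[(\bar z\Theta^2|\Xi)-(\Xi|z)\big]+O(b^4).$$
Up to $O(a^2)$, we have
$$\Theta=az+z^2-az^3,\qquad\Xi=az+\tfrac12z^2-\tfrac a3z^3,\qquad\bar z\Theta^2=2az^2+z^3-2az^4.$$
The last bracket is therefore $\frac23a-a+O(a^2)$. We fix $a$ small, and then $b$ small.
\end{proof}

\subsection{The drift}
Let $\e\le\theta\le1$ and $0\le\tau\le\theta/\e$. By section \ref{Lax}, $u_+$ is bounded in $L^\infty$, and $u_-=O(\e^2)$ in $L^\infty$. Interpolating with (\ref{L1r}), we get $\|u_+-w\|_{L^5}\lesssim\theta^{2/5}$. Notice that $y_0$ and $y_1$ are continuous polynomial functions of $f,\bar f$ for the $L^5$ norm, by the Riesz theorem. Furthermore, by (\ref{drift}),
$$|y_2(u_+)|\lesssim\|(K_u^2-\sigma^2)u_+\|_{L^2}^2=\|(B-\sigma^2)q\|_{L^2}^2\lesssim\e^4\tau^2\le\e^2\theta^2.$$
Set $Y_j=\ee^{-i\sigma^2\tau}y_j(u_+)$. The function $u_+$ solves (\ref{Sz}) with the additional term $\Pi_+(2|u_+|^2u_-+u_+^2\overline{u_-}+\mathcal R)$ on the right hand side. So (\ref{chain}) yields
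$$\dot Y_0=iY_1+O(\e^2),\qquad\dot Y_1=\ell_\tau(u_-)+O(\e^2\theta^{2/5}),\qquad Y_1(0)=0.$$
By (\ref{slave}),
$$\ell_\tau(u_-)=-\tfrac{\e^2}2\ell_\tau(\nu)+\tfrac{\e^2}2\ell_\tau(i|D|^{-1}\dot u_-)+O(\e^2\theta^{2/5}).$$
The integral of the second term is $O(\e^4(1+\tau))$, by an integration by parts and (\ref{neg1}). Integrating twice and using Lemma \ref{mean}, we obtain
$$Y_0(\tau)-Y_0(0)=-\tfrac i4\Lambda\,\e^2\tau^2+O\big(\e^2\tau+\theta^{2/5}\e^2\tau^2\big).$$
Finally, $y_0(w(\tau))=\ee^{i\sigma^2\tau}Y_0(0)$, and $y_0(f)=(f|zf^2)$ is Lipschitz for the $L^1$ norm on bounded subsets of $L^\infty$. Fixing $\theta$ small and $C$ large, we conclude that
$$\|u(\tau)-w(\tau)\|_{L^1}\ge c\,|Y_0(\tau)-Y_0(0)|-\|u_-\|_{L^1}\gtrsim\e^2\tau^2\qquad\text{for }C\le\tau\le\theta/\e.$$
In the original variables, this is (\ref{L1low}).

\begin{thebibliography}{99}

\bibitem{AAK} Adamyan, V.~M., Arov, D.~Z., Krein, M.~G., {\em Analytic properties of Schmidt pairs for a Hankel operator and the generalized Schur--Takagi problem}, Math. USSR Sb. 15 (1971), 31--73.

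\bibitem{Ch} Chen, X., {\em Infinite cascades for the defocusing cubic half-wave equation on the torus}, arXiv:2609.24930 (2026).

\bibitem{CKSTT} Colliander, J., Keel, M., Staffilani, G., Takaoka, H., Tao, T., {\em Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. 181 (2010), 39--113.

\bibitem{GG1} G\'erard, P., Grellier, S., {\em The cubic Szeg\H{o} equation}, Ann. Sci. \'Ec. Norm. Sup\'er. 43 (2010), 761--810.

\bibitem{GG2} G\'erard, P., Grellier, S., {\em Effective integrable dynamics for a certain nonlinear wave equation}, Anal. PDE 5 (2012), 1139--1155; arXiv:1110.5719.

\bibitem{GG3} G\'erard, P., Grellier, S., {\em An explicit formula for the cubic Szeg\H{o} equation}, Trans. Amer. Math. Soc. 367 (2015), 2979--2995.

\bibitem{GG4} G\'erard, P., Grellier, S., {\em The cubic Szeg\H{o} equation and Hankel operators}, Ast\'erisque 389 (2017). The numbering used here is that of arXiv:1508.06814.

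\bibitem{Pe} Peller, V.~V., {\em Hankel operators and their applications}, Springer Monographs in Mathematics, Springer, New York, 2003.

\bibitem{Po} Pocovnicu, O., {\em First and second order approximations for a nonlinear wave equation}, J. Dynam. Differential Equations 25 (2013), 305--333.

\bibitem{Th} Thirouin, J., {\em Optimal bounds for the growth of Sobolev norms of solutions of a quadratic Szeg\H{o} equation}, Trans. Amer. Math. Soc. 371 (2019), 3673--3690.

\bibitem{X} Xu, H., {\em Large-time blowup for a perturbation of the cubic Szeg\H{o} equation}, Anal. PDE 7 (2014), 717--731.

\end{thebibliography}
\end{document}
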